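\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Av}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\cl}{\mathrm{c}}
\newcommand{\fa}{\mathrm{f}}

\begin{document}
\title{Bourgain's Entropy Conjecture in High Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Bourgain's entropy conjecture for the paraboloid in $\R^{n+1}$ when $n\ge180$: if $\|f\|_2=1$, then $|Ef|$ reaches the height $R^{-n/4}$ on $O(R^{n/2+\eps})$ cubes of side $R^{1/2}$. We obtain the same bound for the sphere when $n\ge391$, and the corresponding sharp bound for the cone in every dimension. The proof for the paraboloid combines a rigidity estimate for the Schr\"odinger flow between separated sets with the Szemer\'edi--Trotter theorem. The estimate is not stable under small $C^2$ perturbations of the surface.
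\end{abstract}

\maketitle

\section{Introduction}
We consider the extension operators of the paraboloid, the sphere, and the cone in $\R^{n+1}$:
\begin{gather*}
E_{\mathrm P}f(x,t)=\int_{|\xi|\le1}e^{i(x\cdot\xi+t|\xi|^2)}f(\xi)\,d\xi,\qquad
E_{\mathrm S}f(z)=\int_{\mathbb S^n}e^{iz\cdot\omega}f(\omega)\,d\omega,\\
E_{\mathrm C}f(x,t)=\int_{1\le|\xi|\le2}e^{i(x\cdot\xi+t|\xi|)}f(\xi)\,d\xi .
\end{gather*}
Throughout, $k$ is the number of nonvanishing principal curvatures. Thus $k=n$ for the first two surfaces and $k=n-1$ for the cone. When $E$ is one of these operators, let $N_R(f,\lambda)$ be the number of lattice cubes $Q$ of side $R^{1/2}$ such that $\sup_Q|Ef|\ge\lambda$.

A normalized wave packet of length $R$ has height $R^{-k/4}$, and a random superposition of point sources attains this height on $\sim R^{k/2}$ cubes. Bourgain's \emph{entropy conjecture}, extended to all dimensions by Zhang \cite[Section 6.1.2]{Zhang}, predicts that no function does essentially better. In the form recorded in \cite[Section 1.2]{Wang}, it states that for the paraboloid
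\begin{equation}\label{eq:conj}
N_R(f,cR^{-n/4})\lesssim_{c,\eps}R^{n/2+\eps}\qquad(\|f\|_2=1),
\end{equation}
where only the cubes that meet a ball of radius $R$ are counted.

The closest earlier result is due to X.~Wang \cite{Wang}. Using the method of Du--Li--Wang--Zhang \cite{DLWZ}, Wang obtained \eqref{eq:conj} with the exponent $\frac n2+\frac1{n+3}$ in place of $\frac n2$. For the cone at height $R^{-(n-1)/4}$, the same paper gives the exponent $\frac{n-1}2+\frac{n-1}{n^2+2n-1}$, which is $9/14$ in $\R^3$. To our knowledge, \eqref{eq:conj} was not known in any dimension.

\subsection{The main estimates}
We show that any $R^{k/2}$ cubes satisfy an $\ell^2$ estimate with no power loss.

\begin{theorem}\label{thm:main}
Suppose that one of the following holds:

\textup{(i)} $E=E_{\mathrm P}$ and $n\ge180$;

\textup{(ii)} $E=E_{\mathrm S}$ and $n\ge391$;

\textup{(iii)} $E=E_{\mathrm C}$ and $n\ge2$.

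\noindent Let $R\ge1$, and let $\mathcal Q$ be any family of at most $R^{k/2}$ lattice cubes of side $R^{1/2}$ in $\R^{n+1}$. Then, for every $\eps>0$,
\[
\sum_{Q\in\mathcal Q}\sup_Q|Ef|^2\lesssim_{n,\eps}R^\eps\|f\|_2^2 .
\]
\end{theorem}

Part (i) is the main result, and we outline its proof. The $TT^*$ method handles pairs of cubes at distance at least $R$. At a distance $r<R$ it loses a factor $M\le(R/r)^{n/2}$, which has to be recovered from oscillation. Separation forces the relevant points to occupy $\tau\gtrsim M^2$ different times, so it is enough to gain slightly more than $\tau^{-1/2}$.

Between two time slices, the Schr\"odinger flow is a dilated Fourier transform. We show that two chains of such transforms with the same endpoints can rarely both be large, unless their total dilation factors are either far apart or extremely close. This lets us represent resonant pairs of times as incidences between points and curves. The Szemer\'edi--Trotter theorem bounds the density of these incidences by $\tau^{-2/3}$ in the critical case $\tau\sim M^2$. The representation costs a factor $\tau^{O(1/n)}$, which is why $n$ must be large. The case of clustered times is removed by an induction on scales in which the chains do not backtrack.

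The estimate for two chains (Lemma~\ref{lem:two}) is modeled on the multiplicative inequality of Bentkus--G\"otze \cite{BG} for theta sums. Here the lattice is replaced by arbitrary separated sets, and the proof uses the large sieve in the spirit of Bombieri--Iwaniec \cite{BI}. The third power of a Gram matrix was used for large values by Guth--Maynard \cite{GM}, and our induction is a form of the two-ends reduction of Wolff \cite{W95}. Part (iii) is simpler and needs no oscillation. It follows Ortiz \cite{Ortiz} in reducing to a count of almost null pairs.

\subsection{Consequences}
\begin{corollary}[The entropy conjecture]\label{cor:entropy}
In each case of Theorem~\ref{thm:main}, if $\|f\|_2=1$, $c>0$, and $\lambda\ge cR^{-k/4}$, then
\[
N_R(f,\lambda)\lesssim_{n,c,\eps}R^\eps\lambda^{-2}.
\]
In particular, \eqref{eq:conj} holds for the paraboloid when $n\ge180$ and for the sphere when $n\ge391$. For the cone and every $n\ge2$,
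\[
N_R(f,cR^{-(n-1)/4})\lesssim_{n,c,\eps}R^{(n-1)/2+\eps}.
\]
\end{corollary}

These bounds count cubes in all of $\R^{n+1}$, and they are sharp up to $R^\eps$. For the cone in $\R^3$, the exponent $9/14$ is replaced by $1/2$.

The next proposition shows that no argument with constants uniform under small $C^2$ perturbations can prove \eqref{eq:conj}. Let $E_\Psi$ denote $E_{\mathrm P}$ with $|\xi|^2$ replaced by $\Psi(\xi)$.

\begin{proposition}\label{prop:C2}
Let $n\ge1$ and $\eta>0$. There is $c>0$ such that, for every large $R$, one can find a smooth $\Psi$ with $\|\Psi-|\cdot|^2\|_{C^2}\le\eta$ and an $f$ with $\|f\|_2=1$ for which $|E_\Psi f|\ge cR^{-n/4}$ on an $R^{1/2}$-separated subset of $B(0,R)$ with at least $cR^{\frac n2+\frac1{2n+4}}$ points.
\end{proposition}

\subsection{Organization}
Section~\ref{sec:prelim} contains the tools. In Section~\ref{sec:discrete} we reduce Theorem~\ref{thm:main} and Corollary~\ref{cor:entropy} to a bound for Gram matrices. Section~\ref{sec:paths} proves the rigidity estimate. The paraboloid is treated in Section~\ref{sec:paraboloid}, and the sphere and the cone in Section~\ref{sec:others}. The examples are in Section~\ref{sec:examples}.

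\subsection{Conventions}
Implicit constants may depend on the dimension and on the length $j$ of a path, which never exceeds $7$ in our applications. When a parameter $\Omega\ge2$ is present, $X\lessapprox Y$ means $X\le C\Omega^CY$ with such a constant $C$. The norm of a matrix is its operator norm on $\ell^2$. We identify a function $D$ with the diagonal matrix that it defines. For $Y\subset\Z^n\times\Z$, we write $Y_t=\{x:(x,t)\in Y\}$.

\section{Preliminaries}\label{sec:prelim}
\subsection{The Schr\"odinger kernel}
For $\chi\in C_c^\infty(\R^d)$ supported in $\{|\xi|\le2\}$, put
\[
K_\chi(x,t)=\int e^{i(x\cdot\xi+t|\xi|^2)}\chi(\xi)\,d\xi .
\]
Writing $\chi(\xi)=\int\check\chi(y)e^{-iy\cdot\xi}dy$, we have for $t\ne0$
\[
K_\chi(x,t)=(\pi i/t)^{d/2}\int\check\chi(y)e^{-i|x-y|^2/(4t)}\,dy .
\]
Replace $x$ by $x-x'$ and expand the square. This gives
\begin{equation}\label{eq:kernel}
K_\chi(x-x',t)=|t|^{-d/2}\int\alpha_{t,y}(x)\,\beta_{t,y}(x')\,e^{ix\cdot x'/(2t)}\,d\varkappa(y),
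\end{equation}
where $|\alpha_{t,y}|=|\beta_{t,y}|=1$ and $d\varkappa=\pi^{d/2}|\check\chi|\,dy$ is a finite measure. By integration by parts,
\begin{equation}\label{eq:decay}
|K_\chi(x,t)|\lesssim_N(1+|x|+|t|)^{-N}\qquad\text{if }|x|\ge5|t|.
\end{equation}
If $\chi$ vanishes on $\{|\xi|\le1/2\}$, the same bound holds for $|t|\ge2|x|$.

\subsection{Matrices}
The following two lemmas replace an eigenvector by a bounded vector.

\begin{lemma}\label{lem:flat}
Let $X\subset\Z^{n+1}$ have at most $N$ points, $N\ge2$, and let $G$ be a positive semidefinite matrix indexed by $X$. There are a nonempty $Y\subset X$ and a vector $v$ with $|v|\le\mathbf 1_Y$ such that
\[
\langle Gv,v\rangle\gtrsim(\log N)^{-4}\|G\|\,\#Y,
\]
and such that the cardinalities of the nonempty sets $Y_t$ differ by a factor of at most $2$.
\end{lemma}
\begin{proof}
Let $u$ be a unit vector with $\|G^{1/2}u\|=\|G\|^{1/2}$. The entries of size at most $(4N)^{-1/2}$ form a vector of norm at most $1/2$. Sort the other points by the dyadic size of $|u|$, and then sort each class by the dyadic cardinality of its time slices. One of the resulting $O(\log^2N)$ classes $Y$ satisfies $\|G^{1/2}(u\mathbf 1_Y)\|\gtrsim(\log N)^{-2}\|G\|^{1/2}$. Since $|u|\le2(\#Y)^{-1/2}$ on $Y$, we may take $v=\frac12(\#Y)^{1/2}u\mathbf 1_Y$.
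\end{proof}

\begin{lemma}\label{lem:prune}
Let $H$ be a Hermitian matrix indexed by $Y$, with nonnegative diagonal. Suppose that $|v|\le1$ and $\langle Hv,v\rangle\ge4B\,\#Y$, where $B>0$. Then there are functions $w$ and $D$ on $Y$, both bounded by $1$, such that
\[
\langle H(DH)^{j-1}w,w\rangle\ge B^j\,\#Y\qquad(j\ge1).
\]
\end{lemma}
\begin{proof}
As long as some $z$ has $v(z)\ne0$ and $|Hv(z)|<B$, replace $v(z)$ by $0$. Each replacement lowers $\langle Hv,v\rangle$ by at most $2B$. The final vector $w$ satisfies $\langle Hw,w\rangle\ge2B\,\#Y$, and $|Hw|\ge B$ on its support. Put $D=Bw/(Hw)$ on this support and $D=0$ elsewhere. Then $DHw=Bw$, and the claim follows.
\end{proof}

We also record three bounds for block matrices. Partition the index set into classes, and suppose that a symmetric relation links each class to $O(1)$ classes. Let $H^{\cl}$ consist of the blocks of $H$ between linked classes, and let $H^{\fa}=H-H^{\cl}$. Then $\|H^{\cl}\|$ is at most a constant times the largest norm of a block. Suppose that $G$ is positive semidefinite, that its diagonal blocks have norm at most $A$, and that $|D|\le1$. For each class $Z$ we have $\|G^{1/2}\mathbf 1_Z\|^2\le A$. Hence
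\begin{equation}\label{eq:blocks}
\|H^{\fa}\|\lesssim\|H\|,\qquad\|G^{\cl}\|\lesssim A,\qquad\|(GDG)^{\cl}\|\lesssim\|G\|A .
\end{equation}

\subsection{The large sieve}
Let $r\ge1$, and tile $\R^d$ by half-open cubes $\theta$ of side $1/r$. For a function $\Phi\ge0$ and a ball $B$, put
\[
[\Phi]_B=\sum_{\theta\cap B\ne\varnothing}\sup_\theta\Phi .
\]

\begin{lemma}\label{lem:sieve}
Let $Y\subset[-r,r]^d$ be $r^{1/2}$-separated, and let $B$ be a ball of radius $\rho\ge r^{-1/2}$. If $F(\xi)=\sum_{y\in Y}c(y)e^{iy\cdot\xi}$, then
\begin{equation}\label{eq:sieve}
[|F|^2]_B\lesssim(\rho r)^d\|c\|_2^2 .
\end{equation}
Moreover, for any finite collection of points $\xi_\iota\in B$ and coefficients $b_\iota$,
\begin{equation}\label{eq:dualsieve}
\sum_{y\in Y}\Big|\sum_\iota b_\iota e^{iy\cdot\xi_\iota}\Big|^2
\lesssim(\rho r)^d\sum_\theta\Big(\sum_{\xi_\iota\in\theta}|b_\iota|\Big)^2 .
\end{equation}
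\end{lemma}
\begin{proof}
The cubes that meet $B$ lie in a fixed dilate $CB$. Majorize $\mathbf 1_{CB}$ by a nonnegative function of integral $O(\rho^d)$ with Fourier support in $\{|y|<1/\rho\}$. The separation of $Y$ then gives $\int_{CB}|F|^2\lesssim\rho^d\|c\|_2^2$. The same bound holds for $r^{-|\gamma|}\partial^\gamma F$ with $|\gamma|\le d$. The Sobolev inequality on each $\theta$ now yields \eqref{eq:sieve}. The second bound follows by duality, since
$|\sum_\iota b_\iota F(\xi_\iota)|\le\sum_\theta\sup_\theta|F|\sum_{\xi_\iota\in\theta}|b_\iota|$.
\end{proof}

\subsection{Incidence estimates}
We use the Szemer\'edi--Trotter theorem for pseudolines.

\begin{theorem}[\cite{CEGSW,Szekely}]\label{thm:ST}
Consider at most $N$ points in the plane and at most $N$ graphs of continuous functions on an interval. If any two of the graphs meet at most once, then there are $O(N^{4/3})$ incidences.
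\end{theorem}

\begin{lemma}\label{lem:ST}
Let $I,J\subset[0,r]$ be intervals at positive distance, and let $U\subset I$ and $V\subset J$ each have at most $\tau$ elements. Let $\delta>0$. Suppose that each interval of length $\ell=3r\delta^{1/2}$ contains at most $w$ elements of $U$ and at most $w$ elements of $V$. Then, for arbitrary real functions $\phi$ and $\psi$,
\[
\#\big\{(u,v)\in U\times V:\ \big|\phi(u)+\log|u-v|-\psi(v)\big|\le\delta\big\}\lesssim\tau^{4/3}w^{2/3}.
\]
\end{lemma}
\begin{proof}
We may assume that $w$ is an integer with $1\le w\le\tau$. By taking every $w$-th element, we split each of $U$ and $V$ into $w$ sets that are $\ell$-separated and have at most $2\tau/w$ elements. It suffices to prove the bound $O((\tau/w)^{4/3})$ for one pair $U',V'$ of these sets.

For $(u,v)\in U'\times V'$, put $\gamma_v(u)=-\phi(u)$ if $(u,v)$ is counted, and $\gamma_v(u)=\log|u-v|-\psi(v)$ otherwise. In both cases $\gamma_v(u)$ is within $\delta$ of $\log|u-v|-\psi(v)$. On $I\times J$ we have $\partial_u\partial_v\log|u-v|\ge r^{-2}$. Thus, for $u<u'$ and $v<v'$,
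\[
(\gamma_{v'}-\gamma_v)(u')-(\gamma_{v'}-\gamma_v)(u)\ge\ell^2r^{-2}-4\delta>0 .
\]
Extend each $\gamma_v$ linearly between consecutive points of $U'$. The differences $\gamma_{v'}-\gamma_v$ are strictly increasing, so any two graphs meet at most once. Apply Theorem~\ref{thm:ST} to these graphs and the points $(u,-\phi(u))$.
\end{proof}

The last result of this section is needed only for the cone in $\R^3$. Identify $(x,t)$ with the circle of center $x$ and radius $t$, and fix a small constant $t_0>0$. Let $\mathcal W,\mathcal W'$ be $\delta$-separated sets of circles near the unit circle. They form a \emph{bipartite pair} if each has diameter less than $t_0$ and all distances from $\mathcal W$ to $\mathcal W'$ lie in $(t_0,100t_0)$. A \emph{$\delta$-rectangle} is the $\delta$-neighborhood of an arc of length $(\delta/t_0)^{1/2}$. It is \emph{tangent} to a circle if it lies in the $C\delta$-neighborhood of that circle. Two $\delta$-rectangles are \emph{incomparable} if no $C'\delta$-rectangle contains both. Here $C$ and $C'$ are suitable absolute constants.

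\begin{theorem}[Wolff; {\cite[Lemma 1.4]{W00}}]\label{thm:Wolff}
Let $(\mathcal W,\mathcal W')$ be a bipartite pair with at most $m$ circles. A family of pairwise incomparable $\delta$-rectangles, each tangent to at least $\mu$ circles of $\mathcal W$ and at least $\mu'$ circles of $\mathcal W'$, has cardinality
\[
\lesssim_\eps\delta^{-\eps}\Big(\big(m^2/(\mu\mu')\big)^{3/4}+m/\mu+m/\mu'\Big).
\]
\end{theorem}

\section{The discrete proposition}\label{sec:discrete}
We attach a kernel $K$ to each surface. For the paraboloid, $K=K_\chi$ with $d=n$, where $\chi\ge0$ equals one on the unit ball. For the sphere, $K=E_{\mathrm S}1$. For the cone,
$K(x,t)=\int e^{i(x\cdot\xi+t|\xi|)}\chi(\xi)\,d\xi$,
where $\chi\ge0$ is smooth, radial, compactly supported away from $0$, and equal to one on $\{1\le|\xi|\le2\}$. For a finite set $X$, the Gram matrix $G_X=(K(z-z'))_{z,z'\in X}$ is positive semidefinite, and
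\begin{equation}\label{eq:gram}
\sum_{z\in X}|Ef(z)|^2\le\|G_X\|\,\|f\|_2^2 .
\end{equation}

\begin{proposition}\label{prop:discrete}
In each case of Theorem~\ref{thm:main}, let $s\ge1$, and let $X\subset\Z^{n+1}$ be $s$-separated with $\#X\le s^k$. Then $\|G_X\|\lesssim_\eps s^\eps$ for every $\eps>0$.
\end{proposition}

The proposition is trivial for bounded $s$, so $s$ will be large in its proof.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The Fourier support of $Ef$ lies in $[-2,2]^{n+1}$. By Poisson summation, $Ef(z)=\sum_{w\in\Z^{n+1}}Ef(w)\psi_0(z-w)$ for a fixed Schwartz function $\psi_0$. Hence
\[
|Ef(z)|^2\lesssim\sum_{w\in\Z^{n+1}}(1+|w|)^{-n-2}\,|Ef(\lfloor z\rfloor+w)|^2 .
\]
Choose a point $z_Q$ in each $Q\in\mathcal Q$. The points $\lfloor z_Q\rfloor$ can be divided into $O(1)$ sets that are $R^{1/2}$-separated. Translating $Ef$ amounts to modulating $f$. We may therefore apply \eqref{eq:gram} and Proposition~\ref{prop:discrete}, with $s=R^{1/2}$, for each $w$, and then sum.
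\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:entropy}]
Let $\kappa=\lceil C_0R^\eps\rceil$ with $C_0\ge1$, and put $R'=\kappa^2R\le\kappa^{2+1/\eps}$. Theorem~\ref{thm:main} at scale $R'$, with a sufficiently small exponent, gives
\[
\lambda^2\min\big\{N_{R'}(f,\lambda),\lfloor R'^{\,k/2}\rfloor\big\}\lesssim_\eps\kappa^{1/2}.
\]
On the other hand, $\lambda^2\lfloor R'^{\,k/2}\rfloor\ge c^2\kappa^k/2$. If $C_0$ is large in terms of $n$, $c$, and $\eps$, the minimum must therefore be $N_{R'}(f,\lambda)$. Thus
$N_R(f,\lambda)\le\kappa^{n+1}N_{R'}(f,\lambda)\lesssim_\eps\kappa^{n+2}\lambda^{-2}$.
Since $\eps$ is arbitrary, this proves the corollary.
\end{proof}

\section{Rigidity of paths}\label{sec:paths}
Fix $d\ge1$, $r\ge1$, $\Omega\ge2$, and $m\ge1$, and put
\[
a=mr^{-d/2}.
\]
A \emph{slice} is an $r^{1/2}$-separated subset of $[-r,r]^d$ with at most $m$ points. For a variable $x$ that ranges over a slice, we write $\Av_x=m^{-1}\sum_x$. This is integration against a measure of mass at most one. A real number $p$ is \emph{admissible} if $\Omega^{-1}\le r|p|\le\Omega$.

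\subsection{A counting estimate for cycles}
\begin{lemma}\label{lem:cycle}
Let $j\ge2$, let $y_1,\dots,y_j$ range over given slices, and put $y_{j+1}=y_1$. Let $u_l,v_l$ be admissible, and suppose that $\Delta=|1-\prod_{l=1}^jv_l/u_l|$ is positive. Let $\Phi_1,\dots,\Phi_j\ge0$ satisfy
\begin{equation}\label{eq:Phi}
[\Phi_l]_B\lesssim(\rho r)^d/m
\end{equation}
for all balls $B$ of radius $\rho\ge1$. Suppose that $\Phi_j$ satisfies \eqref{eq:Phi} for all $\rho\ge r^{-1/2}$. Then
\[
\Av_{y_1,\dots,y_j}\prod_{l=1}^j\Phi_l(u_ly_l-v_ly_{l+1})\lessapprox a^{-2j}\Big(\Delta+\frac1{r\Delta}\Big)^d .
\]
\end{lemma}
\begin{proof}
Put $\xi_l=u_ly_l-v_ly_{l+1}$, and let $\theta_l$ be the cube of side $1/r$ that contains $\xi_l$. Let $\lambda_l=u_l^{-1}\prod_{i<l}v_i/u_i$. Then $|\xi_l|\lessapprox1$ and $r\lessapprox|\lambda_l|\lessapprox r$. A telescoping sum gives
\begin{equation}\label{eq:telescope}
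\sum_{l=1}^j\lambda_l\xi_l=\pm\Delta\,y_1,
\end{equation}
where the sign does not depend on the $y_l$.

We use this identity twice. First, if $\theta_1,\dots,\theta_j$ are given, then $y_1$ lies in a ball of radius $\lessapprox1/\Delta$. By separation, there are $\lessapprox(1+r^{-1/2}/\Delta)^d$ choices for $y_1$. Each $y_{l+1}=(u_ly_l-\xi_l)/v_l$ then has $\lessapprox1$ choices. Second, if only $\theta_1,\dots,\theta_{j-1}$ are given, then \eqref{eq:telescope} and the bound $|y_1|\lesssim r$ confine $\xi_j$ to a ball of radius $\lessapprox\Delta+r^{-1/2}$.

Sum first over $\theta_j$ and then over the other cubes, using \eqref{eq:Phi}. The average in the lemma is
\[
\lessapprox m^{-j}\big(1+r^{-1/2}/\Delta\big)^d\big(\Delta+r^{-1/2}\big)^d(r^d/m)^j .
\]
This is the stated bound, because $(\Delta+r^{-1/2})^2/\Delta\le2(\Delta+1/(r\Delta))$.
\end{proof}

\subsection{Two paths with the same endpoints}
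A \emph{path} $\pi$ of length $j$ from a slice $Z_0$ to a slice $Z_j$ consists of slices $Z_1,\dots,Z_{j-1}$, functions $c_l$ on $Z_l$ with $|c_l|\le1$ for $0<l<j$, and admissible numbers $p_1,\dots,p_j$. With $x_l\in Z_l$, its \emph{amplitude} and its \emph{label} are
\begin{gather*}
h_\pi(x_0,x_j)=\Big|\Av_{x_1,\dots,x_{j-1}}\prod_{l=1}^{j-1}c_l(x_l)\,
\exp\Big(i\sum_{l=1}^jp_l\,x_{l-1}\cdot x_l\Big)\Big|,\\
\sigma(\pi)=\sum_{l=1}^j(-1)^l\log|p_l| .
\end{gather*}
Thus $h_\pi\le1$. For $j\ge2$, the \emph{truncation} $\pi'$ is the path from $Z_0$ to $Z_{j-1}$ obtained by deleting $p_j$ and $c_{j-1}$. By the triangle inequality,
\begin{equation}\label{eq:truncate}
h_\pi(x_0,x_j)\le\Av_{x_{j-1}}h_{\pi'}(x_0,x_{j-1}).
\end{equation}

\begin{lemma}\label{lem:two}
Let $\pi$ and $\tilde\pi$ be paths of length $j\ge2$ from $Z_0$ to $Z_j$, with $p_l\tilde p_l>0$ for all $l$. If $\Delta=|\sigma(\pi)-\sigma(\tilde\pi)|$ lies in $(0,1]$, then
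\[
\Av_{x_0,x_j}h_\pi^2\,h_{\tilde\pi}^2\lessapprox a^{-2j}\Big(\Delta+\frac1{r\Delta}\Big)^d .
\]
\end{lemma}
\begin{proof}
For odd $l<j$, put $F_l(\xi)=\Av_{x_l}c_l(x_l)e^{ix_l\cdot\xi}$, and define $\tilde F_l$ in the same way. By \eqref{eq:sieve}, the functions $|F_l|^2$ and $|\tilde F_l|^2$ satisfy \eqref{eq:Phi} for all $\rho\ge r^{-1/2}$.

Suppose first that $j$ is even. Sum over the variables of odd index, and apply the Cauchy--Schwarz inequality in the others. We obtain
\begin{equation}\label{eq:even}
h_\pi(x_0,x_j)^2\le\Av_{x_2,x_4,\dots,x_{j-2}}\prod_{l\text{ odd}}|F_l(p_lx_{l-1}+p_{l+1}x_{l+1})|^2 .
\end{equation}
Multiply by the same bound for $\tilde\pi$, and average over $x_0$ and $x_j$. The result has the form in Lemma~\ref{lem:cycle}, for the cycle of $j$ variables
\[
x_0,\ x_2,\ \dots,\ x_j,\ \tilde x_{j-2},\ \dots,\ \tilde x_2 .
\]
The ratios $v/u$ along this cycle are $-p_{l+1}/p_l$ and $-\tilde p_l/\tilde p_{l+1}$ for odd $l$. Their product is $e^{\sigma(\pi)-\sigma(\tilde\pi)}$. Since $|1-e^{\pm\Delta}|\sim\Delta$, the claim follows.

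Now suppose that $j$ is odd. Put $\xi=p_jx_{j-1}-\tilde p_j\tilde x_{j-1}$, and let $\Av'$ denote the average over $x_{j-1}$ and $\tilde x_{j-1}$. Conjugating the sum that defines $h_{\tilde\pi}$, we can write
\[
h_\pi h_{\tilde\pi}=\big|\Av'\,b\,e^{ix_j\cdot\xi}\big|,\qquad
|b|\le h_{\pi'}(x_0,x_{j-1})\,h_{\tilde\pi'}(x_0,\tilde x_{j-1}),
\]
where $b$ does not depend on $x_j$. Let $\nu_\theta=\Av'\mathbf 1_\theta(\xi)$ and $\Phi_*=(r^d/m)\sum_\theta\nu_\theta\mathbf 1_\theta$. By \eqref{eq:dualsieve} and the Cauchy--Schwarz inequality,
\[
\Av_{x_j}h_\pi^2h_{\tilde\pi}^2\lessapprox\frac{r^d}m\sum_\theta\big(\Av'|b|\mathbf 1_\theta(\xi)\big)^2
\le\Av'\,h_{\pi'}^2\,h_{\tilde\pi'}^2\,\Phi_*(\xi).
\]
The function $\Phi_*$ does not depend on $x_0$. It satisfies \eqref{eq:Phi} for $\rho\ge1$, because $\sum_\theta\nu_\theta\le1$. Apply \eqref{eq:even} to $\pi'$ and $\tilde\pi'$, and average over $x_0$. We obtain the cycle of $j$ variables
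\[
x_0,\ x_2,\ \dots,\ x_{j-1},\ \tilde x_{j-1},\ \dots,\ \tilde x_2,
\]
whose last factor is $|\tilde F_1|^2$. The factor $\Phi_*$ contributes the ratio $\tilde p_j/p_j$, so the product of the ratios is again $e^{\sigma(\pi)-\sigma(\tilde\pi)}$. Lemma~\ref{lem:cycle} completes the proof.
\end{proof}

\subsection{Concentration of the labels}
For most pairs of endpoints, the paths of large amplitude have their labels in a few very short intervals.

\begin{proposition}\label{prop:labels}
Let $\Pi$ be a finite indexed family of paths of length $j\ge2$ from $Z_0$ to $Z_j$, and let $\Gamma\ge1$. There is a function $\cE\ge0$ on $Z_0\times Z_j$ such that, pointwise,
\[
\sum_{\pi\in\Pi}h_\pi\lessapprox\Gamma\,\sup_{\sigma\in\R}\sum_{|\sigma(\pi)-\sigma|\le\Gamma/r}h_\pi+\cE,
\]
and such that $\Av_{x_0,x_j}\cE\lessapprox a^{-j/2}\,\Gamma^{-d/4}\,\#\Pi$.
\end{proposition}
\begin{proof}
Let $h^*$ denote the supremum in the statement. All labels lie in an interval of length $2j\log\Omega$. We can therefore divide $\Pi$ into $\lessapprox\Gamma$ classes $\Pi'$, in each of which the signs of the $p_l$ are fixed and the labels differ by at most $1/\Gamma$. For one class, put
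\[
S=\sum_{\pi\in\Pi'}h_\pi,\qquad
\cE_{\Pi'}=\Big(\sum_{\substack{\pi,\tilde\pi\in\Pi'\\|\sigma(\pi)-\sigma(\tilde\pi)|>\Gamma/r}}h_\pi h_{\tilde\pi}\Big)^{1/2}.
\]
Then $S^2\le Sh^*+\cE_{\Pi'}^2$, so $S\le h^*+\cE_{\Pi'}$. For each pair in the last sum, Lemma~\ref{lem:two} gives $\Av h_\pi^2h_{\tilde\pi}^2\lessapprox a^{-2j}\Gamma^{-d}$. Two applications of the Cauchy--Schwarz inequality yield $\Av\cE_{\Pi'}\lessapprox a^{-j/2}\Gamma^{-d/4}\#\Pi'$. Take $\cE=\sum_{\Pi'}\cE_{\Pi'}$.
\end{proof}

\section{The paraboloid}\label{sec:paraboloid}
In this section $d=n\ge180$.

\subsection{The three-step estimate}
\begin{proposition}\label{prop:three}
Let $r\ge1$ and $\Omega\ge2$, and let $Y\subset\Z^{n+1}\cap[0,r]^{n+1}$ be $r^{1/2}$-separated. Suppose that every nonempty $Y_t$ has at least $m/2$ points, where $m=\max_t\#Y_t$. Suppose also that
\begin{equation}\label{eq:slab}
\#Y\cdot\#\{(x,t)\in Y:t\in I\}\le r^n
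\end{equation}
for every interval $I$ of length $r^{1/2}$. Let $I_0,\dots,I_3\subset[0,r]$ be intervals such that each of the pairs $(I_0,I_1)$, $(I_1,I_2)$, $(I_0,I_2)$, $(I_2,I_3)$ is at distance at least $r/\Omega$. Let $z_l=(x_l,t_l)$ range over the points of $Y$ with $t_l\in I_l$. Then, whenever $|D|\le1$,
\begin{equation}\label{eq:three}
\sum_{z_0,z_3}\Big|\sum_{z_1,z_2}K(z_0-z_1)D(z_1)K(z_1-z_2)D(z_2)K(z_2-z_3)\Big|\lessapprox\#Y .
\end{equation}
\end{proposition}
\begin{proof}
Put
\[
a=mr^{-n/2},\qquad M=r^{-n/2}\#Y,\qquad\tau=2M/a .
\]
At most $\tau$ times are occupied by $Y$, and all sums below are over occupied times. By \eqref{eq:slab}, we have $aM\le1$, and an interval of length $r^{1/2}$ contains at most $2/(aM)$ occupied times.

Insert \eqref{eq:kernel} for the three kernels, and move the three integrals outside the absolute value. Fix the variables of integration. Each quadruple $(t_0,t_1,t_2,t_3)$ then defines a path through the slices $Y_{t_0},\dots,Y_{t_3}$, with
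\[
p_l=\frac1{2(t_{l-1}-t_l)}.
\]
The function $c_l$ is the product of $D(\cdot,t_l)$ and two unimodular factors, and it depends only on $t_{l-1},t_l,t_{l+1}$. In particular, the truncation of the path does not depend on $t_3$. Denote the amplitudes of the path and of its truncation by $h_{t_0t_1t_2t_3}$ and $h_{t_0t_1t_2}$. The label of the truncation is
\[
\phi(t_0,t_1,t_2)=\log|t_0-t_1|-\log|t_1-t_2|,
\]
and the label of the path is $\phi(t_0,t_1,t_2)+\log|t_2-t_3|+\log2$. Since $r^{-3n/2}m^4=r^{n/2}a^4$, it suffices to prove that
\begin{equation}\label{eq:goal}
a^4\Sigma\lessapprox M,\qquad\text{where}\quad\Sigma=\sum_{t_0,\dots,t_3}\Av_{x_0,x_3}h_{t_0t_1t_2t_3}.
\end{equation}
The trivial bound is $a^4\Sigma\le16M^4$. We may therefore assume that $M\ge1$, and hence that $a\le1$. Put $\Gamma=a^{-1/10}$. Since $n\ge180$,
\[
\Gamma^{-n/4}\le a^{9/2}.
\]

\textbf{Paths of length two.}
Fix $t_0$ and $t_2$. On $I_1$ we have
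\[
|\partial_{t_1}\phi|=\frac{|t_0-t_2|}{|t_0-t_1|\,|t_1-t_2|}\ge\frac1{\Omega r}.
\]
Thus $\phi$ lies in a given interval of length $2\Gamma/r$ for $\lessapprox\Gamma$ integers $t_1$. Proposition~\ref{prop:labels} with $j=2$ gives
\begin{equation}\label{eq:step2}
\sum_{t_1}h_{t_0t_1t_2}\lessapprox\Gamma^2+\cE_{t_0t_2},\qquad\Av_{x_0,x_2}\cE_{t_0t_2}\lessapprox a^{7/2}\tau .
\end{equation}

\textbf{Paths of length three.}
For fixed $z_0=(x_0,t_0)$, put
\[
W(t_1,t_2)=\Av_{x_2}h_{t_0t_1t_2}(x_0,x_2).
\]
By \eqref{eq:truncate}, $h_{t_0t_1t_2t_3}(x_0,x_3)\le W(t_1,t_2)$ for all $t_3$ and $x_3$. For each $t_3$, choose $\psi(t_3)\in\R$ to maximize the sum of $W(t_1,t_2)$ over the pairs that satisfy
\[
\big|\phi(t_0,t_1,t_2)+\log|t_2-t_3|-\psi(t_3)\big|\le\Gamma/r .
\]
Then define
\[
N(t_2)=\max_{\varphi\in\R}\#\big\{t_3:\big|\varphi+\log|t_2-t_3|-\psi(t_3)\big|\le\Gamma/r\big\}\le\tau .
\]
The functions $W$, $\psi$, and $N$ depend on $z_0$. For each $t_0$ and $t_3$, apply Proposition~\ref{prop:labels} with $j=3$ to the paths indexed by $(t_1,t_2)$. The error has average $\lessapprox a^3\tau^2$. Summing over $t_0$ and $t_3$, we obtain
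\begin{equation}\label{eq:step3}
\Sigma\lessapprox\Gamma\sum_{t_0}\Av_{x_0}\sum_{t_2}N(t_2)\sum_{t_1}W(t_1,t_2)+a^3\tau^4 .
\end{equation}

\textbf{The incidence count.}
For each $t_2$, choose a value $\varphi(t_2)$ that attains $N(t_2)$. Lemma~\ref{lem:ST} applies with $\delta=\Gamma/r$ and $w\sim\Gamma^{1/2}/(aM)$. Uniformly in $z_0$, it gives
\begin{equation}\label{eq:incid}
\sum_{t_2}N(t_2)\lesssim\tau^{4/3}\,\Gamma^{1/3}(aM)^{-2/3}.
\end{equation}
By \eqref{eq:step2}, $\sum_{t_1}W(t_1,t_2)\lessapprox\Gamma^2+\Av_{x_2}\cE_{t_0t_2}$. Substitute this into \eqref{eq:step3}. We use \eqref{eq:incid} for the term $\Gamma^2$ and the bound $N\le\tau$ for the error, and find that
\[
\Sigma\lessapprox\Gamma^{10/3}\tau^{7/3}(aM)^{-2/3}+\Gamma a^{7/2}\tau^4+a^3\tau^4 .
\]
Since $\Gamma^{10/3}=a^{-1/3}$ and $\tau=2M/a$, it follows that
\[
a^4\Sigma\lessapprox M(aM)^{2/3}+M(aM)^3\le2M .
\]
This proves \eqref{eq:goal}.
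\end{proof}

\subsection{The induction on scales}
We now prove Proposition~\ref{prop:discrete} in case (i). The norm of a positive semidefinite matrix is at most the sum of the norms of its diagonal blocks. We may therefore assume that $\#X\le c_ns^n$ for a small constant $c_n$. Put $\Omega=s^\eps$. Let $A(r)$ be the largest value of $\|G_{X'}\|$ over the sets $X'\subset X$ whose times lie in an interval of length $r$.

By \eqref{eq:decay} and the separation of $X$, we have $A(s/10)\lesssim1$. By \eqref{eq:kernel}, $|K(x,t)|\lesssim s^{-n}$ for $|t|\ge s^2$. Entries of size $O(s^{-n})$ contribute $O(1)$ to the norm. Dividing time into intervals of length $s^2$ and using \eqref{eq:blocks}, we get $\|G_X\|\lesssim A(s^2)+1$. We shall prove that
\begin{equation}\label{eq:recursion}
A(r)\lesssim(\log s)^{12}\big(A(r/\Omega)+\Omega^C\big),\qquad s/10\le r\le s^2,
\end{equation}
where $C$ depends only on $n$. After $O(1/\eps)$ iterations, this gives $\|G_X\|\lesssim_\eps s^{(C+1)\eps}$, as required.

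Divide the $x$-space into cubes of side $r$, and link the cubes at distance at most $5r$. By \eqref{eq:decay} and \eqref{eq:blocks}, $A(r)\lesssim\Lambda+1$, where $\Lambda=\|G_{X'}\|$ for some $X'\subset X$ contained in a space-time cube of side $r$. After an integer translation, $X'\subset[0,r]^{n+1}$. Lemmas~\ref{lem:flat} and~\ref{lem:prune} provide a set $Y\subset X'$ with time slices of comparable sizes, and functions $w,D$ bounded by $1$, such that $G=G_Y$ satisfies
\begin{equation}\label{eq:lower}
\langle GDGDGw,w\rangle\gtrsim(\log s)^{-12}\Lambda^3\,\#Y,\qquad\|G\|\le\Lambda .
\end{equation}
Since $r^{1/2}\le s\le10r$, a time interval of length $r^{1/2}$ carries $O((r/s)^n)$ points of $Y$. As $\#Y\le c_ns^n$, the condition \eqref{eq:slab} holds.

Divide $[0,r]$ into intervals of length $r/\Omega$, the last of which may be shorter. Link each interval to itself and to its neighbors. With the notation of \eqref{eq:blocks}, put
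\[
T=(G^{\fa}DG^{\fa})^{\fa}\,DG^{\fa}.
\]
Then
\[
GDGDG-T=GDGDG^{\cl}+(GDG)^{\cl}DG^{\fa}+(G^{\cl}DG+G^{\fa}DG^{\cl})^{\fa}DG^{\fa}.
\]
By \eqref{eq:blocks}, each term on the right has norm $O(\Lambda^2A(r/\Omega))$. The matrix $T$ is a sum over $O(\Omega^4)$ quadruples of intervals, each with exactly the separation required in Proposition~\ref{prop:three}. The absolute values of its entries therefore have sum $\lessapprox\#Y$. Since $|w|\le1$, \eqref{eq:lower} gives
\[
\Lambda^3\lesssim(\log s)^{12}\big(\Lambda^2A(r/\Omega)+\Omega^C\big).
\]
This implies \eqref{eq:recursion} and proves Theorem~\ref{thm:main}(i).

\begin{remark}
Part \textup{(i)} also holds with $|\xi|^2$ replaced by $\xi\cdot J\xi$, where $J$ is diagonal with entries $\pm1$. The phase in \eqref{eq:kernel} becomes $x\cdot Jx'/(2t)$, and one applies $J$ to the slices of odd index in each path.
\end{remark}

\section{The sphere and the cone}\label{sec:others}
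\subsection{Reduction to two cubes}
By Lemma~\ref{lem:flat}, it suffices to show that $\langle G_Xv,v\rangle\lesssim_\eps s^\eps\#Y$ whenever $Y\subset X$ and $|v|\le\mathbf 1_Y$. Take a symmetric Whitney decomposition of the pairs $z\ne z'$ into products $Q\times Q'$ of dyadic cubes. Put $r=\operatorname{diam}(Q\cup Q')$. The side length of the cubes and their distance are comparable to $r$, and each cube occurs in $O(1)$ products.

For both surfaces, $|K(z)|\lesssim(1+|z|)^{-k/2}$. Hence the diagonal and the products with $r>s^2$ contribute $O(\#Y)$. Products with $r<s$ contribute nothing. Fix a product with $s\le r\le s^2$, and put $Z=Y\cap(Q\cup Q')$. Let $H$ be the Hermitian matrix on $Z$ formed by the blocks $Q\times Q'$ and $Q'\times Q$ of $G_Z$. There are $O(\log s)$ scales, so it remains to prove that
\begin{equation}\label{eq:twocubes}
\langle Hv,v\rangle\lesssim_\eps s^\eps m,\qquad\text{where}\quad m=\#Z\lesssim\min\{s^k,(r/s)^{n+1}\}.
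\end{equation}

\subsection{The sphere}
We use Section~\ref{sec:paths} with $d=n+1\ge392$ and a constant $\Omega$. After a translation, $Z$ is a slice. The geometric mean of the two bounds for $m$ gives
\[
a=mr^{-d/2}\lesssim s^{-1/2}\le r^{-1/4}.
\]
In particular, $a\le1$ and $r\lesssim a^{-4}$.

Let $\chi\ge0$ be smooth, supported in $\{1/2\le|\xi|\le2\}$, and equal to one on the unit sphere. Fourier inversion in the variable $|\xi|^2$ gives
\[
K(z)=c\int_\R e^{-it}K_\chi(z,t)\,dt .
\]
For $|z|\sim r$, \eqref{eq:decay} and the sentence after it allow us to restrict the integral to $r/C\le|t|\le Cr$. This changes the entries of $H$ by $O(s^{-n})$, which is harmless, and $H$ remains Hermitian.

Suppose that $\langle Hv,v\rangle=4Bm$ with $B>0$, and apply Lemma~\ref{lem:prune} with $j=7$. Insert \eqref{eq:kernel}, and write each integral in $t$ as an average of sums over translates of $\Z$. The indicator functions of $Q$ and $Q'$ occur in one of two alternating patterns, and we absorb them into the functions $c_l$. For some choice of the pattern and of the averaging variables,
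\[
B^7m\lesssim r^{-7d/2}m^8S_7=m\,a^7S_7,\qquad
S_j=\sum_{t_1,\dots,t_j}\Av_{x_0,x_j}h_{t_1\dots t_j}.
\]
Here each $t_l$ ranges over a $1$-separated set with $|t_l|\sim r$. The amplitude $h_{t_1\dots t_j}$ belongs to a path with all slices equal to $Z$ and with $p_l=1/(2t_l)$. Its truncation has amplitude $h_{t_1\dots t_{j-1}}$, because $c_l$ depends only on $t_l$ and $t_{l+1}$.

Put $\Gamma=a^{-1/4}$. If $t_1,\dots,t_{j-1}$ are fixed, the label lies in a given interval of length $2\Gamma/r$ for $O(\Gamma)$ values of $t_j$. Proposition~\ref{prop:labels} and \eqref{eq:truncate} give
\[
S_j\lesssim\Gamma^2S_{j-1}+a^{-j/2}\Gamma^{-d/4}r^j\lesssim a^{-1/2}S_{j-1}+a^{d/16-9j/2}.
\]
We have $S_1\lesssim r\lesssim a^{-4}$, and $d/16\ge4j-7/2$ for $j\le7$. By induction, $S_j\lesssim a^{-(j+7)/2}$ for $j\le7$. Hence $B\lesssim1$, which proves \eqref{eq:twocubes} and Theorem~\ref{thm:main}(ii).

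\subsection{The cone}
Polar coordinates and stationary phase give the standard bound
\[
|K(x,t)|\lesssim_N(1+|x|+|t|)^{-(n-1)/2}\big(1+\big||x|-|t|\big|\big)^{-N}.
\]
Let $0<\eps<1/2$. Call a pair $z\in Z\cap Q$, $z'\in Z\cap Q'$ \emph{almost null} if $\big||x-x'|-|t-t'|\big|\le s^\eps$, and let $P$ be the number of such pairs. The other pairs contribute $O(m)$ to \eqref{eq:twocubes}. With $L=r/s$, it therefore suffices to prove that
\begin{equation}\label{eq:null}
P\lesssim_\eps s^{O(\eps)}(sL)^{(n-1)/2}m .
\end{equation}

Suppose first that $n\ge3$. Let $\nu$ be a smooth positive measure with compact support on $\{|x|=|t|\}\setminus\{0\}$, equal to surface measure on a large fixed annulus. Then $|\widehat\nu(\zeta)|\lesssim|\zeta|^{-(n-1)/2}$. Splitting $\nu$ at frequency $\lambda\gtrsim1$, we obtain for every measurable set $U$
\[
\langle\mathbf 1_U*\nu,\mathbf 1_U\rangle\lesssim\lambda|U|^2+\lambda^{-(n-1)/2}|U| .
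\]
When $|U|\lesssim1$, the choice $\lambda=|U|^{-2/(n+1)}$ gives the classical bound $O(|U|^{2n/(n+1)})$; compare \cite{Littman}. Let $U$ be the $3/L$-neighborhood of $r^{-1}Z$. It is a union of balls with bounded overlap, and $|U|\sim mL^{-n-1}$. Each almost null pair contributes $\gtrsim L^{-2n-1}$ to the left-hand side. Therefore
\[
P\lesssim Lm^{\frac{2n}{n+1}}=m\cdot L\,m^{\frac12}\,m^{\frac{n-3}{2(n+1)}}
\lesssim m\cdot L\,s^{\frac{n-1}2}L^{\frac{n-3}2},
\]
where we used both bounds for $m$ in \eqref{eq:twocubes}. This is \eqref{eq:null}.

Now let $n=2$. Subdivide $Q$ and $Q'$ into $O(1)$ smaller cubes. After a translation and a dilation by a factor comparable to $1/r$, each pair of smaller cubes gives a bipartite pair of circles. Take $\delta\sim s^\eps/r$. We use two standard facts from \cite[Section 1]{W00}; see also \cite{Ortiz}. First, there is a pairwise incomparable family of $\delta$-rectangles such that the circles of each almost null pair are tangent to a common member. Second, the circles tangent to one rectangle correspond to points within $O(\delta^{1/2})$ of a light ray.

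Before rescaling, these points lie in a tube of length $O(r)$ and radius $O(s^{1+\eps/2})$. Such a tube contains $O(s^\eps L)$ points of $Z$. Sum Theorem~\ref{thm:Wolff} over dyadic $\mu,\mu'\lesssim s^\eps L$, with weights $\mu\mu'$. This gives
\[
P\lesssim_\eps s^{O(\eps)}\big(m^{3/2}L^{1/2}+mL\big).
\]
Since $m\le s$ and $L\le s$, \eqref{eq:null} follows. This completes the proof of Proposition~\ref{prop:discrete} and of Theorem~\ref{thm:main}.

\section{Necessary conditions}\label{sec:examples}
\subsection{Random point sources}
Choose points $z_1,\dots,z_N$ in distinct lattice cubes of side $R^{1/2}$. Let $g$ be the restriction to the surface of $\omega\mapsto\sum_l\pm e^{-iz_l\cdot\omega}$, with independent random signs. The expectation of $\|g\|_2^2$ is $c_0N$, where $c_0=E1(0)$. Conditioning on all signs but the $l$-th shows that $|Eg(z_l)|\ge c_0$ with probability at least $1/2$. Thus some choice of signs gives $\|g\|_2^2\lesssim N$ and $|Eg(z_l)|\ge c_0$ for at least $N/4$ indices. Taking $N$ to be a small multiple of $\lambda^{-2}$, we see that Corollary~\ref{cor:entropy} is sharp up to $R^\eps$ for all small $\lambda$ in its range.

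\subsection{Perturbations of the paraboloid}
We prove Proposition~\ref{prop:C2}. Convex curves through many lattice points go back to Jarn\'ik \cite{Jarnik}, and the random perturbation below follows an idea of Cairo--Zhang \cite{CZ}.

We may assume that $\eta$ is small. Put $s=R^{1/2}$ and $\ell=s^{-(n+1)/(n+2)}$. Choose $(\vartheta,w)$ uniformly from $[0,1]^n\times[0,2\pi/s]$. Call a point $\xi\in(2\pi/s)\Z^n\cap B(0,1/2)$ \emph{good} if $|\xi|^2$ lies within $\eta\ell^2$ of
\begin{equation}\label{eq:lattice}
\vartheta\cdot\xi+w+(2\pi/s)\Z .
\end{equation}
These events are pairwise independent, and each has probability $\eta\ell^2s/\pi$. Since $\ell^{n+2}s^{n+1}=1$, the expected number of good points is $\sim\eta\ell^{-n}$. The expected number of pairs of distinct good points at distance at most $2\ell$ is $O(\eta^2\ell^{-n})$. For some $(\vartheta,w)$, there is therefore a $2\ell$-separated set $\Xi$ of $\sim\eta\ell^{-n}$ good points.

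Add to $|\xi|^2$ a bump of radius $\ell$ and height at most $\eta\ell^2$ at each point of $\Xi$, so that the resulting function $\Psi$ takes a value in \eqref{eq:lattice} there. Then $\|\Psi-|\cdot|^2\|_{C^2}\lesssim\eta$. Let $f$ be the normalized indicator function of the $\ell/s$-neighborhood of $\Xi$, a set of measure $\sim\eta s^{-n}$. Consider the points
\[
(x,t)=s(b-q\vartheta,\,q),\qquad(b,q)\in\Z^n\times\Z,\qquad|(x,t)|\le c's/\ell .
\]
At each of them, $x\cdot\xi+t\Psi(\xi)\in tw+2\pi\Z+O(c')$ on the support of $f$. For small $c'$ we get $|E_\Psi f(x,t)|\gtrsim_\eta s^{-n/2}$. These points are $s$-separated, they lie in $B(0,R)$, and their number is $\sim\ell^{-n-1}=s^{n+1/(n+2)}$. After $\eta$ is divided by a constant, this proves the proposition.

\subsection{The remaining cases}
We have not optimized the thresholds $180$ and $391$. Some restriction on the dimension is inherent in our argument, because the error in Proposition~\ref{prop:labels} decays only like $\Gamma^{-d/4}$. In low dimensions, and in particular in the plane, \eqref{eq:conj} remains open.

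\begin{thebibliography}{99}
\bibitem{BG} V.~Bentkus and F.~G\"otze, \emph{On the lattice point problem for ellipsoids}, Acta Arith. \textbf{80} (1997), 101--125.
\bibitem{BI} E.~Bombieri and H.~Iwaniec, \emph{On the order of $\zeta(\frac12+it)$}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. \textbf{13} (1986), 449--472.
\bibitem{CZ} H.~Cairo and R.~Zhang, \emph{Power loss for the Mizohata--Takeuchi conjecture on $C^k$ convex hypersurfaces}, arXiv:2512.08064.
\bibitem{CEGSW} K.~Clarkson, H.~Edelsbrunner, L.~Guibas, M.~Sharir, and E.~Welzl, \emph{Combinatorial complexity bounds for arrangements of curves and spheres}, Discrete Comput. Geom. \textbf{5} (1990), 99--160.
\bibitem{DLWZ} X.~Du, J.~Li, H.~Wang, and R.~Zhang, \emph{$L^p$ weighted Fourier restriction estimates}, arXiv:2404.10951.
\bibitem{GM} L.~Guth and J.~Maynard, \emph{New large value estimates for Dirichlet polynomials}, arXiv:2405.20552.
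\bibitem{Jarnik} V.~Jarn\'ik, \emph{\"Uber die Gitterpunkte auf konvexen Kurven}, Math. Z. \textbf{24} (1926), 500--518.
\bibitem{Littman} W.~Littman, \emph{$L^p$--$L^q$ estimates for singular integral operators arising from hyperbolic equations}, Proc. Sympos. Pure Math. \textbf{23} (1973), 479--481.
\bibitem{Ortiz} A.~Ortiz, \emph{A sharp weighted Fourier extension estimate for the cone in $\R^3$ based on circle tangencies}, J. Anal. Math. \textbf{159} (2026), 747--800.
\bibitem{Szekely} L.~Sz\'ekely, \emph{Crossing numbers and hard Erd\H{o}s problems in discrete geometry}, Combin. Probab. Comput. \textbf{6} (1997), 353--358.
\bibitem{Wang} X.~Wang, \emph{Cone restriction estimates under half-scale dimensional conditions}, arXiv:2610.16294.
\bibitem{W95} T.~Wolff, \emph{An improved bound for Kakeya type maximal functions}, Rev. Mat. Iberoam. \textbf{11} (1995), 651--674.
\bibitem{W00} T.~Wolff, \emph{Local smoothing type estimates on $L^p$ for large $p$}, Geom. Funct. Anal. \textbf{10} (2000), 1237--1288.
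\bibitem{Zhang} R.~Zhang, ICM survey, Section 6.1.2, as cited in \cite{Wang}.
\end{thebibliography}
\end{document}
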